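\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\sss}{\mathrm{ss}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\ov}{\overline}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

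\begin{document}
\title{On Heegner points in dihedral extensions of given degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over $\BQ$ and let $n\geq 5$. We find an imaginary quadratic field $K$ and infinitely many ring class characters $\chi$ of order exactly $n$ such that $L(s,E,\chi)$ has a simple zero at $s=1$. We do this for every $E$ when $n$ is even, for every $n$ when $E$ is semistable of analytic rank at most one, and in several further cases. In all these cases $E$ gains rank in infinitely many dihedral extensions of degree $2n$.
\end{abstract}
\maketitle

\section{Introduction}
Fix an elliptic curve $E/\BQ$ of conductor $N$ and a finite group $G$. It is natural to ask whether $E$ acquires new points of infinite order in infinitely many extensions of $\BQ$ with Galois group $G$. For symmetric groups such points can be written down \cite{Dok}\cite{LOT}. For cyclic groups of prime order at least $7$, David, Fearnley and Kisilevsky \cite{DFK} predict that the answer is no. For dihedral groups the root numbers predict that it is yes. Mazur and Rubin \cite{MR} proved the corresponding growth of Selmer groups in many cases, but to pass from Selmer groups to points one needs finiteness of Tate--Shafarevich groups.

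Let $K$ be an imaginary quadratic field in which all primes dividing $N$ split, and let $\chi$ be a ring class character of $K$ of order $n$ and of conductor prime to $N$. The field cut out by $\chi$ is dihedral of degree $2n$ over $\BQ$. The Rankin--Selberg $L$-function $L(s,E,\chi)$ has sign $-1$, and Heegner points supply the expected points exactly when $L'(1,E,\chi)\neq0$. This leads to the following problem.

\begin{prob}\label{prob}
Given $E$ and $n$, are there infinitely many such $\chi$ of order exactly $n$ with $L'(1,E,\chi)\neq 0$?
\end{prob}

The nonvanishing theorems of Cornut \cite{Cor} and Vatsal \cite{Vat}, for conductor $p^k$ with $k\to\infty$, and of Michel and Venkatesh \cite{MV}, for class group characters of large discriminant, do not allow the order to be fixed. For Dirichlet characters of fixed order, Fearnley, Kisilevsky and Kuwata \cite{FKK} and Kriz and Nordentoft \cite{KN} obtained nonvanishing central values by congruences. Their work is the closest to ours.

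Let $\omega$ be the mod $p$ cyclotomic character. We call $p$ an \emph{Eisenstein prime} of $E$ if $E[p]^{\sss}\simeq 1\oplus\omega$. This holds for instance when $E$ has a rational point of order $p$. Our main result is the following.

\begin{thm}\label{main}
Let $E/\BQ$ be an elliptic curve and let $n\geq5$. Assume one of the following conditions.
\begin{enumerate}
\item[(a)] $n$ is even.
\item[(b)] $E$ has analytic rank at most one, and $n$ is divisible by $9$ or by a prime $p\geq5$ such that $p^2\nmid N$ or $E[p]$ is irreducible.
\item[(c)] $n$ is divisible by a power $p^a\geq5$ of an Eisenstein prime $p$ of $E$.
\item[(d)] $n$ is divisible by a good ordinary prime $p\geq5$ which divides no Tamagawa number of $E$ and for which the mod $p$ representation is surjective.
\end{enumerate}
Then there is an imaginary quadratic field $K$, in which all primes dividing $N$ split, with the following property. For large $X$ there are $\gg X/\log X$ ring class characters $\chi$ of $K$, of order $n$ and of conductor at most $X$ and prime to $N$, such that $L'(1,E,\chi)\neq0$.
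\end{thm}

Every odd $n\geq5$ is divisible by $9$ or by a prime $p\geq5$. So Problem \ref{prob} is solved for all $n\geq5$ when $E$ has analytic rank at most one and either is semistable or has no rational isogeny of prime degree at least $5$. For a curve without CM, of any rank, condition (d) holds for a set of $n$ of density one, because by theorems of Serre the primes in (d) have density one. We do not solve the problem in full. The orders $n\leq4$ are not treated, nor are the odd orders which escape (b)--(d), and the field $K$ is chosen in terms of $E$ and $n$.

\begin{coro}\label{points}
Under the assumptions of Theorem \ref{main}, there are infinitely many dihedral extensions $L/\BQ$ of degree $2n$, all cyclic over the same imaginary quadratic field, such that every faithful irreducible representation of $\Gal(L/\BQ)$ occurs exactly once in $E(L)\otimes\BC$.
\end{coro}

The proof has two parts. In the first we start from one nonzero Heegner point and add auxiliary primes $\ell$ to the conductor, chosen so that the Euler factor in the norm relation is a $p$-adic unit. This is the idea of the horizontal $p$-adic $L$-functions of \cite{KN}, which we carry out directly in Mordell--Weil groups.

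If $p$ is Eisenstein and the characters have $p$-power order, there are no such primes $\ell$. The second part deals with this case. As in Kriz and Li \cite{KL}, we compare $p$-adic logarithms of Heegner points modulo $p$ with those of a modular unit. Comparisons of this kind go back to Mazur \cite{Maz} and Gross \cite{Gr84}. At any single character of $p$-power order the congruence reads $0\equiv0$, so we keep it in the group ring, which is a truncated polynomial ring with one variable for each auxiliary prime. We choose the primes in a chain, so that each vanishing Euler factor uses up only a small power of one variable. The product of all these factors is then nonzero. This part needs no assumption on the rank of $E$.

Section 2 selects the auxiliary primes, and section 3 recalls what we need about Heegner points. Section 4 finds fields $K$ with class number prime to $p$. Sections 5 and 6 contain the two parts of the argument, and section 7 combines them. Section 8 gives two examples.

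\section{Ring class fields}
Throughout, $K$ has discriminant $D<-4$. For $c\geq1$, let $\CO_c$ be the order of conductor $c$ and let $H_c$ be its ring class field. Let $h=\#\Pic(\CO_K)$, and write $\sigma_\fa$ for the Artin symbol of an ideal $\fa$. For a prime $\ell\nmid D$ there is an exact sequence
\begin{equation}\label{seq}
1\to C_\ell\to\Pic(\CO_\ell)\to\Pic(\CO_K)\to1,\qquad C_\ell=(\CO_K/\ell)^\times/(\BZ/\ell)^\times.
\end{equation}
The group $C_\ell$ is the inertia group of $H_\ell/K$ at each prime above $\ell$. If $\ell$ is inert, it is cyclic of order $\ell+1$. If $\ell=\lambda\ov\lambda$ splits, then $\alpha\mapsto\alpha/\ov\alpha \bmod\lambda$ identifies it with $\BF_\ell^\times$. Whenever a prime $p$ is under discussion, we fix an embedding $\ov\BQ\subset\ov\BQ_p$. Let $f=\sum a_kq^k$ be the newform of $E$.

\begin{lem}\label{good}
Let $p$ be a prime with $(D,Np)=1$, let $a\geq1$, and let $\chi_0$ be a ring class character of conductor $c_0$. Assume one of the following.
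\begin{enumerate}
\item[1.] The prime-to-$p$ part of $\chi_0$ is ramified above a prime $t\nmid Np$.
\item[2.] The order of $\chi_0$ is a power of $p$, possibly $1$, and $E[p]^{\sss}$ is not of the form $\omega^i\oplus\omega^{1-i}$.
\end{enumerate}
Then there is a set $\CP$ of split primes $\ell=\lambda\ov\lambda$, of positive density and prime to $c_0Np$, such that for $\ell\in\CP$:
\begin{enumerate}
\item[(i)] $H_\ell$ contains a cyclic extension $L_\ell/K$ of degree $p^a$ which is totally ramified above $\ell$;
\item[(ii)] $a_\ell-\chi_0(\sigma_\lambda)-\chi_0(\sigma_\lambda)^{-1}$ is a $p$-adic unit.
\end{enumerate}
\end{lem}
\begin{proof}
Write $\Pic(\CO_K)$ as a direct product of cyclic groups of orders $h_j$, generated by integral ideals $\fa_j$. In case 1 take the $\fa_j$ prime to $t$. Let $\fa_j^{h_j}=(\alpha_j)$, and let $\Omega$ be the field generated over $K(\mu_{p^a})$ by the $p^a$-th roots of all $\alpha_j$ and $\ov\alpha_j$. It is Galois over $\BQ$. Suppose that $\ell$ is large and splits completely in $\Omega$. Then $C_\ell/C_\ell^{p^a}$ has order $p^a$ and each $\alpha_j$ is trivial in it. So the pushout of (\ref{seq}) to this quotient splits, which gives (i).

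By the Chebotarev density theorem it remains to find $g\in\Gal(\ov\BQ/\Omega)$ whose trace on $E[p]$ is not congruent to $\chi_0(g)+\chi_0(g)^{-1}$. In case 1, take $g$ in an inertia group above $t$ such that the order of $\zeta=\chi_0(g)$ is not a power of $p$. It fixes $\Omega$ and $E[p]$, and $2-\zeta-\zeta^{-1}=(1-\zeta)(1-\zeta^{-1})$ is a $p$-adic unit.

In case 2, suppose there is no such $g$. Then every element of $\Gal(\ov\BQ/\Omega)$ has trace $2$ and determinant $1$ on $E[p]$, so this group acts through a $p$-group. Now $\Omega/K(\mu_p)$ is a $p$-extension, and $K\cap\BQ(E[p])=\BQ$ since $(D,Np)=1$. Hence $\BQ(E[p])/\BQ(\mu_p)$ is a $p$-extension. Then $E[p]^{\sss}$ is a sum of two powers of $\omega$ with product $\omega$, which was excluded.
\end{proof}

The next lemma provides the chain of primes used in section 6. Assume that all primes dividing $Np$ split in $K$ and that $p\nmid h$. Let $\nu=p^a\geq5$. Put $m=p$ if $p$ is odd and $m=4$ if $p=2$, so that $m\mid\nu$. Let $r_1,\dots,r_{s-1}$ be the primes dividing $Np$, where we omit the prime $2$ if $p=2$. Fix a prime $\fr_j$ of $K$ above each $r_j$.

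\begin{lem}\label{chain}
There are distinct primes $\ell_0,\dots,\ell_s$ not dividing $2NpD$, and cyclic quotients $G_i=\langle g_i\rangle$ of $\Gal(H_{\ell_i}/K)$, with the following properties.
\begin{enumerate}
\item[1.] The map $\Gal(H_{\ell_0\cdots\ell_i}/K)\to G_0\times\dots\times G_i$ is surjective for every $i$.
\item[2.] The prime $\ell_0$ is inert, the $p$-part of $\ell_0+1$ is $m$, and $\#G_0=m$. Every $\sigma_{\fr_j}$ is trivial in $G_0$. If $p=2$, the Artin symbol of either prime above $2$ generates $G_0$.
\item[3.] For $i\geq1$, the prime $\ell_i=\lambda_i\ov\lambda_i$ is split, $\ell_i\equiv1\bmod\nu$, and $\#G_i=\nu$. The image of $\sigma_{\lambda_i}$ in $G_0\times\dots\times G_{i-1}$ is $(1,\dots,1,g_{i-1})$.
\item[4.] For $1\leq j\leq s-1$, the element $\sigma_{\fr_j}$ is trivial in $G_i$ for $i<j$ and generates $G_j$.
\end{enumerate}
Moreover, with $\ell_0,\dots,\ell_{s-1}$ fixed, $\ell_s$ can be any member of a set of primes of positive density.
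\end{lem}
\begin{proof}
Write $\fr_j^h=(\varpi_j)$. Since $p\nmid h$, the $p$-part of $\Pic(\CO_\ell)$ is the $p$-part of $C_\ell$, and in it $\sigma_{\fr_j}$ generates the same subgroup as $\varpi_j$. We take for $G_i$ the quotient of this cyclic group of the stated order. It is generated by inertia above $\ell_i$, which gives 1.

Let $\Omega_0$ be generated over $K(\mu_m)$ by the $m$-th roots of all $\varpi_j$ and $\ov\varpi_j$. We claim that $\mu_{pm}\not\subset\Omega_0$. For odd $p$, the group $\Gal(K(\mu_p)/K)$ acts on $\Gal(\Omega_0/K(\mu_p))$ through $\omega\neq1$, whereas it acts trivially on $\Gal(K(\mu_{p^2})/K(\mu_p))$. For $p=2$, the numbers $\varpi_j,\ov\varpi_j$ generate odd powers of distinct odd primes, so every nontrivial subextension of $\Omega_0/K(\mu_4)$ ramifies at an odd prime. This proves the claim.

We may therefore choose $\ell_0$ with Frobenius equal to complex conjugation on $\Omega_0$ but not on $\mu_{pm}$. Then $\ell_0$ is inert, the $p$-part of $\ell_0+1$ is $m$, and each $\varpi_j$ is an $m$-th power modulo $\ell_0$. If $p=2$, then $-\ell_0\equiv5\bmod8$, so the primes above $2$ are inert in $K(\sqrt{-\ell_0})\subset H_{\ell_0}$. This gives 2.

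Put $\varepsilon_j=\varpi_j/\ov\varpi_j$. Their valuations show that the $\varepsilon_j$ are independent in $K^\times/K^{\times p}$. They remain independent modulo $p$-th powers in $K(\mu_\nu)$. For $p=2$ this again follows from the valuations. For odd $p$ it holds because $\mu_p\not\subset K$, so that an element of $K$ with a $p$-th root in an abelian extension already has one in $K$. Hence the field $\Omega_1$ generated by the $\nu$-th roots of the $\varepsilon_j$ has group $(\BZ/\nu)^{s-1}$ over $K(\mu_\nu)$.

Suppose that $\ell_0,\dots,\ell_{i-1}$ have been chosen. The extension $\Omega_1/K$ is unramified above them, so it is linearly disjoint from the extension with group $G_0\times\dots\times G_{i-1}$. By Chebotarev, there is a positive density of degree one primes $\lambda_i$ satisfying 3, such that $\varepsilon_j$ is a $\nu$-th power modulo $\lambda_i$ for $j>i$ and, if $i<s$, $\varepsilon_i$ is not a $p$-th power modulo $\lambda_i$. This gives 4 and the last assertion.
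\end{proof}

\section{Heegner points}
From now on all primes dividing $N$ split in $K$. Fix an ideal $\fn$ with $\CO_K/\fn\simeq\BZ/N$, and a parametrization $\varphi:X_0(N)\to E$ of minimal degree with $\varphi(\infty)=0$. For $c$ prime to $N$, let
\[x_c=\bigl(\BC/\CO_c,\ (\fn\cap\CO_c)^{-1}/\CO_c\bigr)\in X_0(N)(H_c),\qquad y_c=\varphi(x_c).\]
For a prime $\ell\nmid cND$, the divisor $T_\ell x_c$ consists of the conjugates of $x_{c\ell}$ over $H_c$, together with $\sigma_\lambda x_c$ and $\sigma_\lambda^{-1}x_c$ when $\ell=\lambda\ov\lambda$ splits \cite{Gr84}. Therefore
\begin{equation}\label{norm}
\Tr_{H_{c\ell}/H_c}\,y_{c\ell}=\begin{cases}a_\ell\, y_c,&\ell\text{ inert},\\ (a_\ell-\sigma_\lambda-\sigma_\lambda^{-1})\,y_c,&\ell\text{ split}.\end{cases}
\end{equation}
For a ring class character $\chi$ of conductor $c$ prime to $N$, put
\[y_\chi=\sum_{\sigma\in\Gal(H_c/K)}\chi(\sigma)^{-1}\sigma y_c\in E(H_c)\otimes\ov\BQ.\]
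By (\ref{norm}), if $c'$ is squarefree and prime to $cND$, then the $\chi$-component of $y_{cc'}$ is a multiple of $y_\chi$. We will use this without further comment. We also need three known theorems.

\begin{thm}\label{GZ}
We have $y_\chi\neq0$ if and only if $L'(1,E,\chi)\neq0$. In that case the $\chi$-eigenspace of $E(H_c)\otimes\ov\BQ$ has dimension one.
\end{thm}
The first assertion is the Gross--Zagier formula for ring class characters, see \cite[Theorem 1.1]{CST}. The second is Kolyvagin's theorem as extended in \cite{BD}\cite{Nek}. Note that $E$ cannot have CM by $K$, since $(D,N)=1$.

\begin{thm}[\cite{BFH}\cite{MM}\cite{FH}]\label{seed}
Let $E'/\BQ$ be an elliptic curve and let $M$ be a multiple of its conductor. There is a fundamental discriminant $d\neq1$, prime to $M$, such that the twist of $E'$ by $d$ has analytic rank at most one. If $E'$ itself has analytic rank at most one, there is an imaginary quadratic field $K$, in which all primes dividing $M$ split, such that $L(s,E'/K)$ has a simple zero at $s=1$.
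\end{thm}

Let $c$ be a squarefree product of inert primes $\ell\nmid Np$ with $\ell+1\equiv a_\ell\equiv0\bmod p$. Choose generators $\tau_\ell$ of the factors of $\Gal(H_c/H_1)=\prod_{\ell\mid c} C_\ell$. Kolyvagin's derived point is
\[P_c=\sum_{\sigma}\sigma\prod_{\ell\mid c}\Bigl(\sum_{i=1}^{\ell}i\tau_\ell^i\Bigr)y_c,\]
where $\sigma$ runs over representatives for $\Gal(H_1/K)$. Its class modulo $pE(H_c)$ does not depend on the representatives. The following case of the refined Kolyvagin conjecture is needed only for part (d) of Theorem \ref{main}.

\begin{thm}[Burungale--Castella--Grossi--Skinner \cite{BCGS}]\label{kol}
Let $p$ be as in Theorem \ref{main}(d). Assume that $D$ is odd and that $p$ splits in $K$. Then $P_c\notin pE(H_c)$ for some $c$ as above.
\end{thm}

\section{Class numbers}
We need fields with class number prime to $p$ in which given primes split. Results of this kind are due to Wiles \cite{Wil} and to Beckwith, Raum and Richter \cite{BRR}. We also need the prime $2$ to split, so we give a proof. As in the work of the latter authors, it exploits the small divisors which appear in class number relations.

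\begin{prop}\label{class}
Let $p$ be a prime and let $M_0\geq1$. There is an imaginary quadratic field of class number prime to $p$ in which all primes dividing $6pM_0$ split.
\end{prop}
\begin{proof}
For $p=2$, take $\BQ(\sqrt{-t})$ for a prime $t\equiv-1\bmod 24M_0$. Now let $p$ be odd, and suppose that there is no such field. Let $M_1$ be the odd part of $3pM_0$ and put $M=2^7M_1$. Choose $b$ with $b\equiv5\bmod2^7$ and $b\equiv-1\bmod M_1$.

Let $k$ be a nonsquare positive integer prime to $M$, and let $\psi$ be an even character modulo $M$, of conductor $M_\psi$. The Eichler--Selberg formula \cite[Theorem 2.2]{SV} gives the trace of $T_k$ on $S_2(M,\psi)$ as
\[-\frac12\sum_{t^2<4k}\sum_{e}h_w\Bigl(\frac{t^2-4k}{e^2}\Bigr)\kappa_e\sum_x\psi(x)\;-\sum_{\substack{d\mid k\\ d<\sqrt k}}d\sum_{c}\phi(\delta_c)\psi(y)\;+\;\mathbf 1_{\psi=1}\sum_{d\mid k}d.\]
Here $h_w$ is the class number of an order, weighted only at the discriminants $-3$ and $-4$. The $\kappa_e$ are integers independent of $\psi$, and $x$ runs over a set of roots of $x^2-tx+k$ modulo $M$ which is also independent of $\psi$. In the second term $\phi$ is Euler's function, $\delta_c=(c,M/c)$, and $c$ runs over the divisors of $M$ with $\delta_c\mid(M/M_\psi,\,k/d-d)$. The class $y$ modulo $M/\delta_c$ is defined by $y\equiv d\bmod c$ and $y\equiv k/d\bmod M/c$.

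Take $k=\ell\ell'$ with primes $\ell\equiv1$ and $\ell'\equiv b\bmod M$, and average over the $\phi(M)/2$ even characters. In the first term only $x\equiv\pm1$ survive. For these $t\equiv\pm(1+b)$, so $t^2-4k\equiv(1-b)^2\bmod M$. This is $16$ modulo $2^7$ and $4$ modulo $M_1$. Hence all primes dividing $M$ split in $\BQ(\sqrt{t^2-4k})$. By assumption, $p$ divides the class number of this field, and so of all its orders. Thus the average of the first term lies in $p\BZ_p$.

Since $\phi(M/\delta_c)/\phi(M)=1/\delta_c$, the average of the second term is $-\sum_d d\,w(d,k/d)$. Here $w(d,d')$ is the sum of $\phi(\delta_c)/\delta_c$ over those $c\mid M$ for which $d\equiv\epsilon\bmod c$ and $d'\equiv\epsilon\bmod M/c$ for some sign $\epsilon$. For $(d,d')\equiv(1,b)$ we must have $\epsilon=1$ and $M/c\in\{1,2,4\}$. So $w(1,b)=1+\frac12+\frac12=2$, and $w(b,1)=2$ by symmetry. We obtain
\[\frac{2}{\phi(M)}\Bigl(\Tr\bigl(T_\ell T_{\ell'}\mid S_2(\Gamma_1(M))\bigr)-(\ell+1)(\ell'+1)\Bigr)\equiv-2-2\min(\ell,\ell')\mod p\BZ_p.\]
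The Hecke algebra is a finitely generated $\BZ$-module. So there is an infinite set of primes $\ell\equiv1\bmod M$ on which $\ell$ and $T_\ell$ are constant modulo $p\phi(M)$, and likewise for $\ell'$. On these two sets the left side is constant modulo $p$. But $\min(\ell,\ell')$ takes both values $1$ and $-1$ modulo $p$, a contradiction.
\end{proof}

\section{Raising the order of a character}

\begin{prop}\label{raise}
Let $\chi_0$ have conductor $c_0$ prime to $N$, and assume $y_{\chi_0}\neq0$. Let $p$ and $a\geq 1$ satisfy the assumptions of Lemma \ref{good}, with $p^{a+1}$ not dividing the order $n_0$ of $\chi_0$. Then there is a finite set of primes $S$ such that, for every $\ell$ in a set of primes of positive density, there is a ring class character $\chi$ with the following properties.
\begin{enumerate}
\item[1.] $y_\chi\neq0$, and $\chi$ has order $\mathrm{lcm}(n_0,p^a)$.
\item[2.] The conductor of $\chi$ is prime to $N$ and divides $c_0\ell\prod_{t\in S}t$, and the restriction of $\chi$ to inertia above $\ell$ has order $p^a$.
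\end{enumerate}
\end{prop}
\begin{proof}
Let $\CP$ and $L_\ell$ be given by Lemma \ref{good}, and let $\CO=\BZ_p[\chi_0]$. For a finite set $S\subset\CP$, let $M_S$ be the compositum of $H_{c_0}$ and the $L_\ell$ with $\ell\in S$. By ramification,
\[\Gal(M_S/K)=\Gal(H_{c_0}/K)\times G_S,\qquad G_S=\prod_{\ell\in S}G_\ell,\]
where $G_\ell\simeq\BZ/p^a$ is the inertia group above $\ell$. Put $\Lambda_S=(E(M_S)/E(M_S)_\tor)\otimes\CO$ and $c_S=c_0\prod_{\ell\in S}\ell$, and define
\[z_S=\sum_{\sigma\in\Gal(H_{c_0}/K)}\chi_0(\sigma)^{-1}\sigma\,\Tr_{H_{c_S}/M_S}\,y_{c_S}\in\Lambda_S.\]
Then $z_\emptyset\neq0$. For $\ell\in\CP\setminus S$, relation (\ref{norm}) gives
\begin{equation}\label{unit}
\sum_{g\in G_\ell}g\,z_{S\cup\{\ell\}}=u\,z_S,
\end{equation}
where $u\in\CO[G_S]$ has augmentation $a_\ell-\chi_0(\sigma_\lambda)-\chi_0(\sigma_\lambda)^{-1}$. The ring $\CO[G_S]$ is local, so $u$ is a unit.

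Say that $\ell$ is \emph{bad for $S$} if $y_{\chi_0\psi}=0$ for every character $\psi$ of $G_{S\cup\{\ell\}}$ which is faithful on $G_\ell$. In that case $z_{S\cup\{\ell\}}$ is fixed by the subgroup of order $p$ in $G_\ell$, and (\ref{unit}) gives
\[z_S\in p\,\CO[G_{S\cup\{\ell\}}]\,z_{S\cup\{\ell\}}.\]
Start from the empty set and keep adding a prime which is bad for the current set. After $k$ steps we have a set $S$ with $z_\emptyset\in p^k\Lambda_S$. As $\Lambda_S$ is torsion free, in fact $z_\emptyset\in p^k\Lambda_S^{G_S}$.

The group $G_S$ is generated by inertia groups at primes not dividing $Np$, so it acts trivially on $E(M_S)[p^\infty]$. Hence $\Lambda_S^{G_S}/\Lambda_\emptyset$ embeds in $\mathrm{Hom}(G_S,E(M_S)[p^\infty])\otimes\CO$, which is killed by $p^a$. Thus $p^az_\emptyset\in p^k\Lambda_\emptyset$, and this bounds $k$.

So the process stops at a set $S$ for which no $\ell\in\CP\setminus S$ is bad. For each such $\ell$, some $\chi=\chi_0\psi$ has the required properties.
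\end{proof}

\section{Heegner points modulo an Eisenstein prime}
This section proves the following statement. Nothing is assumed about $L(s,E/K)$.

\begin{thm}\label{eis}
Let $p$ be an Eisenstein prime of $E$ and let $\nu=p^a\geq5$. Assume that all primes dividing $Np$ split in $K$ and that $p\nmid h$. Let $\ell_0,\dots,\ell_s$ be as in Lemma \ref{chain}. Then there is a character $\chi$ of $G=G_0\times\dots\times G_s$, faithful on $G_s$, with $y_\chi\neq0$. In particular $\chi$ has order $\nu$ and is ramified above $\ell_s$.
\end{thm}

Let $R$ be the product of the primes dividing $Np$, and let $N'=NR^2$. Choose an ideal $\fn'\subset\fn$ with $\CO_K/\fn'\simeq\BZ/N'$. For $d\mid N'$, let $\fd$ be the divisor of $\fn'$ of norm $d$. In particular this defines $\fp$, and $\fr$ for each prime $r\mid N$. Choose the embedding $\ov\BQ\subset\ov\BQ_p$ so that it induces $\fp$. The conclusions of Lemma \ref{chain} are unchanged if $\fr_j$ is replaced by its conjugate, so we may assume $\fr_j\mid\fn'$.

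Using $\fn'$, we regard $x_c$ as a point of $X_0(N')$ for $c$ prime to $Np$. Let $V_d$ be the degeneracy map which divides by the subgroup of order $d$. It acts on $q$-expansions by $q\mapsto q^d$. By the theory of complex multiplication, it sends $x_c$ to the image of $\sigma_\fd x_c$ at the lower level.

By the \emph{ordinary locus} we mean the rigid analytic locus where the elliptic curve is ordinary and the $p$-part of the level structure is connected. It contains all conjugates of $x_c$ over $K$. A \emph{$p$-adic modular function} is a rigid analytic function on it. By the $q$-expansion principle \cite{Katz}, such a function is determined by its $q$-expansion at $\infty$. If this expansion is integral, or divisible by $p$, then so are all the values of the function.

\subsection{Logarithms of Heegner points}
Let $\log_E:E(\ov\BQ_p)\to\ov\BQ_p$ be the logarithm attached to the invariant differential which pulls back to $f\,dq/q$. Define integers $b_d$, for $d\mid R^2$, by $\sum_d b_dd^{-z}=\prod_{r\mid Np}L_r(z,E)^{-1}$, where $L_r$ is the Euler factor at $r$. The next lemma comes from the work of Bertolini, Darmon and Prasanna \cite{BDP} and of Kriz and Li \cite{KL}. We recall the argument, which allows any reduction at $p$.

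\begin{lem}\label{log}
The series $F=\sum_{(k,Np)=1}k^{-1}a_kq^k$ is a $p$-adic modular function, and on the ordinary locus
\[F(x)=\sum_{d\mid R^2}\frac{b_d}{d}\log_E\varphi(V_dx).\]
\end{lem}
\begin{proof}
Let $f^\flat=\sum_d b_df(q^d)=\sum_{(k,Np)=1}a_kq^k$. Then $F$ is the limit of $(q\frac{d}{dq})^{(p-1)p^j-1}f^\flat$ as $j\to\infty$, so it is a $p$-adic modular form of weight zero. Both sides of the identity have differential $f^\flat dq/q$. Both are analytic on each residue disc, because $\varphi V_d$ maps an open disc into a translate of the formal group of a semistable model of $E$. So their difference is constant on each residue disc.

Now sum over the correspondence $U_p$, which takes the quotients by the $p$ \'etale subgroups of order $p$. This kills $F$ and $f^\flat dq/q$, as their $q$-expansions show. It therefore sends the morphism $\sum_d b_d(R^2/d)\,\varphi V_d:X_0(N')\to E$ to a constant morphism, which is zero by evaluation at $\infty$. So it kills both sides of the identity. The $p$ quotients of a given point lie in a single residue disc, and every ordinary residue disc arises in this way. Hence all the constants are zero.
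\end{proof}

\subsection{A modular unit}
For lattices $\Lambda\subset\Lambda'$ of index $\ell_0$, put $u(\Lambda,\Lambda')=\Delta(\Lambda')/\Delta(\Lambda)$. This is a unit on $Y_0(\ell_0)$ over $\BZ[1/\ell_0]$, with $q$-expansion $\ell_0^{12}\Delta(q^{\ell_0})/\Delta(q)$. The product formula for $\Delta$ gives the classical identity
\begin{equation}\label{prod}
\prod_{\Lambda'}u(\Lambda,\Lambda')=\ell_0^{12},
\end{equation}
where $\Lambda'$ runs over the $\ell_0+1$ lattices containing $\Lambda$ with index $\ell_0$. On the ordinary locus $V_p$ lifts Frobenius, so $u^p/(u\circ V_p)\equiv1\bmod p$. We define a $p$-adic modular function by
\[e=\frac1{24p}\log\frac{u^p}{u\circ V_p}.\]
Put $\Sigma=\sum_{k\geq1}k^{-1}\sigma_1(k)q^k$, where $\sigma_1(k)$ is the sum of the divisors of $k$. Since $\log(\Delta/q)=-24\Sigma$, the $q$-expansion of $e$ is
\begin{equation}\label{qexp}
e=\beta-(V_{\ell_0}-1)(1-p^{-1}V_p)\Sigma,\qquad\beta=\frac{p-1}{2p}\log_p\ell_0.
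\end{equation}
The $p$-part of $\ell_0+1$ is $m$, so $\log_p\ell_0\in m\BZ_p^\times$ and $\beta$ is a unit. The $k$-th coefficient of $(1-p^{-1}V_p)\Sigma$ is $\sum_{d\mid k,\,p\nmid d}d^{-1}$. Hence $e$ takes integral values. It also follows from (\ref{qexp}) that
\begin{equation}\label{hecke}
\sum_{w'\in T_\ell w}e(w')=(\ell+1)\,e(w)\qquad\text{for primes }\ell\nmid p\ell_0.
\end{equation}

Consider the operator
\[\CE=(1-V_p)\prod_{r\mid N,\ r\neq p}(1-V_r)(1-r^{-1}V_r).\]
It kills constants, and $\CE(1-p^{-1}V_p)\Sigma=\sum_{(k,Np)=1}k^{-1}\sigma_1(k)q^k$. Since $p$ is Eisenstein, $a_k\equiv\sigma_1(k)\bmod p$ for $(k,Np)=1$. So on the ordinary locus of $X_0(N'\ell_0)$ we have
\begin{equation}\label{cong}
(V_{\ell_0}-1)F\equiv-\CE e\mod p.
\end{equation}

\subsection{The group ring}
Put $c_i=\ell_1\cdots\ell_i$, with $c_0=1$. Let $w_i\in X_0(N'\ell_0)(H_{\ell_0c_i})$ be the point given by the lattices $\CO_{c_i}\subset\ell_0^{-1}\CO_{\ell_0c_i}$ and the ideal $\fn'$. It lies above $x_{c_i}$, and $V_{\ell_0}w_i=x_{\ell_0c_i}$. Define
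\[\gamma_i=\sum_{\sigma\in\Gal(H_{\ell_0c_i}/K)}e(\sigma w_i)\,\sigma^{-1}\in\ov\BF_p[G_0\times\dots\times G_i],\]
where the coefficients are reduced modulo the maximal ideal of $\ov\BZ_p$. With $X_i=g_i-1$, we have
\[\ov\BF_p[G]=\ov\BF_p[X_0,\dots,X_s]/(X_0^m,X_1^\nu,\dots,X_s^\nu).\]
Order the monomials lexicographically, comparing first the exponents of $X_s$, then those of $X_{s-1}$, and so on. For $z\neq0$, let $\ini(z)$ be the smallest monomial occurring in $z$. If $\ini(z)\,\ini(z')\neq0$ in this ring, then $zz'\neq0$ and $\ini(zz')=\ini(z)\,\ini(z')$.

\begin{lem}\label{lead}
For $0\leq i\leq s$ we have $\gamma_i\neq0$ and $\ini(\gamma_i)=X_0^2X_1^2\cdots X_{i-1}^2$.
\end{lem}
\begin{proof}
Since $\ell_0$ is inert, the conjugates of $w_0$ are all the $\ell_0+1$ points above each of the $h$ conjugates of $x_1$. By (\ref{prod}), the sum of $e$ over each such fibre is $\frac1{24p}\log\ell_0^{12(p-1)}=\beta$. So the augmentation of $\gamma_0$ is $h\beta\neq0$, which means $\ini(\gamma_0)=1$.

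Let $i\geq1$. As in section 3, the divisor $T_{\ell_i}w_{i-1}$ consists of the conjugates of $w_i$ over $H_{\ell_0c_{i-1}}$ together with $\sigma_{\lambda_i}^{\pm1}w_{i-1}$. By (\ref{hecke}) and Lemma \ref{chain}(3),
\[\gamma_i\big|_{X_i=0}=(\ell_i+1-g_{i-1}-g_{i-1}^{-1})\,\gamma_{i-1}=-g_{i-1}^{-1}X_{i-1}^2\,\gamma_{i-1}.\]
By induction $\ini(\gamma_{i-1})$ does not involve $X_{i-1}$. Also $X_{i-1}^2\neq0$, because $m\geq3$. So the right side is nonzero, with smallest monomial $X_0^2\cdots X_{i-1}^2$. Every monomial involving $X_i$ is larger than this one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eis}]
Write $c=c_s$ and put
\[\theta=\sum_{\sigma\in\Gal(H_{\ell_0c}/K)}\bigl(F(\sigma x_{\ell_0c})-F(\sigma x_c)\bigr)\,\sigma^{-1}\in\ov\BZ_p[G].\]
Evaluate (\ref{cong}) at the conjugates of $w_s$, on which $V_d$ acts as $\sigma_\fd$ for $d\mid R^2$. We find that the reduction of $\theta$ is
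\[\ov\theta=-(1-\sigma_\fp)\prod_{r\mid N,\ r\neq p}(1-\sigma_\fr)(1-r^{-1}\sigma_\fr)\cdot\gamma_s.\]
By Lemma \ref{chain}(4), $\ini(1-\sigma_{\fr_j})=X_j$. For $r_j\neq p$, the monomial $\ini(1-r_j^{-1}\sigma_{\fr_j})$ is $X_j$ if $r_j\equiv1\bmod p$, and is $1$ otherwise. For odd $p$ this accounts for all the factors, since $p$ is one of the $r_j$. For $p=2$ we also have $\ini(1-\sigma_\fp)=X_0$, by Lemma \ref{chain}(2).

Together with Lemma \ref{lead}, the product of the smallest monomials of all the factors is
\[X_0^{k_0}X_1^{k_1}\cdots X_{s-1}^{k_{s-1}},\]
where $k_0=2$ for odd $p$, $k_0=3$ for $p=2$, and $k_j\leq4$ for $j\geq1$. Thus $k_0<m$ and $k_j<\nu$. So this monomial is nonzero, and it does not involve $X_s$. It follows that
\[(g_s^{\nu/p}-1)\,\ov\theta=X_s^{\nu/p}\,\ov\theta\neq0.\]
Hence there is a character $\chi$ of $G$ with $\chi(g_s^{\nu/p})\neq1$ and $\chi(\theta)\neq0$. The first condition says that $\chi$ is faithful on $G_s$. By Lemma \ref{log},
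\[\chi(\theta)=\Bigl(\sum_{d\mid R^2}\frac{b_d}{d}\chi(\sigma_\fd)\Bigr)\sum_{\sigma}\chi(\sigma)^{-1}\log_E(\sigma y_{\ell_0c}-\sigma y_c).\]
Since $\log_E$ is a homomorphism, the $\chi$-component of $y_{\ell_0c}-y_c$ is nonzero. This component is a multiple of $y_\chi$, so $y_\chi\neq0$.
\end{proof}

\section{Nontriviality of Heegner points of given order}
We first note how to pass from one prime factor of $n$ to the others. Suppose that all primes dividing $Nn$ split in $K$. Let $\chi_0$ be a character of order dividing $n$, with $y_{\chi_0}\neq0$, whose $p$-part is ramified above some prime $t\nmid Nn$. Then case 1 of Lemma \ref{good} holds for every prime $p'\mid n$ other than $p$. So Proposition \ref{raise} raises the $p'$-part of the order to the $p'$-part of $n$. Taking $\ell\nmid Nn$ there, we get a character whose $p'$-part is ramified above a prime not dividing $Nn$, and we can repeat the step with any other prime factor of $n$.

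In each case below, the last step is an application of Proposition \ref{raise} or of Theorem \ref{eis}. For every prime $\ell$ in a set of positive density, it gives a character whose conductor is $\ell$ times a bounded integer. This yields the bound $\gg X/\log X$, and Theorem \ref{GZ} turns $y_\chi\neq0$ into $L'(1,E,\chi)\neq0$.

\begin{proof}[Proof of Theorem \ref{main}]
We treat the cases in the order (c), (a), (b), (d). Let $p^a$ denote the full power of $p$ dividing $n$.

(c) By Proposition \ref{class}, choose $K$ with $p\nmid h$ in which all primes dividing $6Nn$ split. Theorem \ref{eis} gives characters of order $p^a$ ramified above $\ell_s$, and we take $\ell_s\nmid n$. Then we add the other prime factors of $n$ as above.

(a) By Theorem \ref{seed}, there is a fundamental discriminant $d\neq1$, prime to $Nn$, such that the twist $E^d$ has analytic rank at most one. By the same theorem there is a field $K$, in which all primes dividing $6Nnd$ split, such that $L(s,E^d/K)$ has a simple zero. The character $\chi_0$ of $K(\sqrt d)/K$ is a ring class character ramified exactly above the primes dividing $d$. We have $L(s,E,\chi_0)=L(s,E^d/K)$, so $y_{\chi_0}\neq0$.

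If $n$ is not a power of $2$, we add the odd prime factors of $n$, and then raise the $2$-part. Suppose that $n$ is a power of $2$, so that $n\geq8$. If $E[2]$ is irreducible, then case 2 of Lemma \ref{good} holds for $\chi_0$ and $p=2$, and Proposition \ref{raise} applies. If $E[2]$ is reducible, then $2$ is an Eisenstein prime and we are in case (c).

(b) Let $p$ be the prime in the statement, with $p=3$ in the case of $9$. Suppose first that $E[p]^{\sss}\simeq\omega^i\oplus\omega^{1-i}$ for some $i$. Then $p$ is Eisenstein. This is clear for $p=3$. For $p\geq5$, the assumption forces $E$ to be semistable at $p$, and reducibility excludes supersingular reduction, so the characters of inertia at $p$ are $1$ and $\omega$. As $p^a\geq5$, we are in case (c).

Otherwise, use Theorem \ref{seed} to choose $K$, with all primes dividing $6Nn$ split, such that $L(s,E/K)$ has a simple zero. Case 2 of Lemma \ref{good} holds for $\chi_0=1$. Proposition \ref{raise} gives characters of order $p^a$, and we add the other prime factors of $n$.

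(d) Choose $K$ as in (c), and let $c$ be given by Theorem \ref{kol}. Let $C=\Gal(H_c/H_1)$, and let $L\subset H_c$ be the maximal subextension of exponent dividing $p$ over $K$. Since $p\nmid h$, we can choose the representatives $\sigma$ in the definition of $P_c$ to have order prime to $p$. Then $\Gal(H_c/L)$ is the disjoint union of the cosets $\sigma C^p$. Modulo $p$, each operator $\sum_i i\tau_\ell^i$ is invariant under $\tau_\ell^p$. Therefore
\[P_c\in\BZ[\Gal(L/K)]\cdot\Tr_{H_c/L}\,y_c+pE(H_c).\]
Surjectivity of the mod $p$ representation gives $E(H_c)[p]=0$, so all torsion points of $E(H_c)$ lie in $pE(H_c)$. Hence $\Tr_{H_c/L}\,y_c$ is not torsion, and $y_{\chi_0}\neq0$ for some $\chi_0$ of order $1$ or $p$. Case 2 of Lemma \ref{good} holds for $\chi_0$, and we finish as in (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{points}]
Let $L$ be the field cut out by a character $\chi$ from Theorem \ref{main}. The faithful characters of $\Gal(L/K)$ are the algebraic conjugates $\chi'$ of $\chi$, and $y_{\chi'}\neq0$ for each of them. By Theorem \ref{GZ}, each $\chi'$ occurs once in $E(L)\otimes\BC$. The faithful irreducible representations of $\Gal(L/\BQ)$ are induced from the $\chi'$, so Frobenius reciprocity gives the result.
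\end{proof}

\section{Two examples}
Let $E=X_0(11)$, which is semistable of analytic rank zero. Theorem \ref{main} applies for every $n\geq5$. Consider $n=5^a$. A prime $\ell\neq5,11$ can divide the conductor of a ring class character of this order only if it is inert with $\ell\equiv-1\bmod5$, or split with $\ell\equiv1\bmod5$. Since $a_\ell\equiv\ell+1\bmod5$, the Euler factor in (\ref{norm}) is a nonunit in both cases, so the method of section 5 does not apply. In $K=\BQ(\sqrt{-19})$ the primes $5$ and $11$ split and the class number is one. Theorem \ref{eis} applies with $s=3$. So for every $a\geq1$ there are infinitely many ring class characters of $\BQ(\sqrt{-19})$ of order $5^a$, with conductor a product of at most four primes, for which $L'(1,E,\chi)\neq0$.

Let $E$ be the curve $y^2+y=x^3+x^2-2x$, of conductor $389$ and rank two. Here $y_\chi=0$ for the trivial character of every $K$. The Tamagawa number is one, the mod $p$ representation is surjective for all $p$, and $5$ and $7$ are ordinary primes. So parts (a) and (d) of Theorem \ref{main} apply, in particular, to every $n\geq5$ divisible by $2$, $5$ or $7$. The orders $n=3^a$ are not covered for this curve.

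\end{document}
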